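\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage,url}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\row}{Row}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ai}{Ai}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}

\title{The Airy sheet and asymptotic homomesy in products of three chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rowmotion on order ideals of a product of two chains is a rotation in disguise, and many statistics are homomesic under it. For three chains the rotation is lost, and C.~Vorland showed that cardinality need not be homomesic. In this paper, we determine how rowmotion acts on the outer layers of a typical order ideal of $[an]\times[bn]\times[cn]$. We prove that these layers converge, jointly in space and time, to the extended Airy sheet, so that rowmotion at the arctic boundary belongs to the Kardar--Parisi--Zhang universality class. The proof combines a general form of recombination with a new characterization of the limit by a local collision rule. As corollaries, the height of a single column in any fixed layer is asymptotically homomesic, and in the first layer it follows the Tracy--Widom law along the orbit of almost every order ideal. We conclude by showing that almost every order ideal has orbit size divisible by $(a+b+c)n-1$.
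\end{abstract}

\maketitle

\section{Introduction}

Rowmotion sends an order ideal of a poset to the ideal generated by the minimal elements of its complement. On a product of two chains it is equivalent to a rotation of binary words \cite{SW}, and J.~Propp and T.~Roby \cite{PR} proved that cardinality is \emph{homomesic}: it has the same average on every orbit. Order ideals of a product of three chains $[A]\times[B]\times[C]$ are plane partitions in a box, and there rowmotion is much harder to describe. Put $q=A+B+C-1$. When one chain has two elements, P.~Cameron and D.~Fon-der-Flaass \cite{CF} showed that $\row^q$ is the identity, and C.~Vorland \cite{Vorland} showed that cardinality is homomesic. Both statements fail for larger boxes. Some traces of them survive in every box. K.~Dilks, O.~Pechenik, and J.~Striker \cite{DPS} identified rowmotion with $K$-promotion of increasing tableaux and showed that it \emph{resonates} with frequency $q$. Pechenik \cite{Pe17} proved that the outer frame of the tableau returns after $q$ steps, and with R.~Patrias \cite{PP} deduced that no orbit size is coprime to $q$. Certain antipodal pairs of columns on the outside of the box are homomesic \cite{Pe17,Vorland}. These results constrain the orbits, but they do not say how a large plane partition moves.

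In this paper, we answer that question for the outer layers of a uniformly random order ideal of $[an]\times[bn]\times[cn]$. At a single moment the picture is well known. The outer layers follow the arctic ellipse of H.~Cohn, M.~Larsen, and Propp \cite{CLP}, and their fluctuations, of order $n^{1/3}$, converge to the Airy line ensemble \cite{Petrov,AH}. We find the limit of their motion under rowmotion. It is the \emph{Airy sheet} of D.~Dauvergne, J.~Ortmann, and B.~Vir\'ag \cite{DOV}, in the extended form constructed by Dauvergne and L.~Zhang \cite{DZ}. This is the universal limit of last passage percolation and of random growth in the Kardar--Parisi--Zhang class. Here it is produced by a deterministic action, and the only randomness is the choice of the initial ideal.

\textbf{Our first main theorem}, Theorem \ref{thm:main}, says that any fixed number of outer layers, observed over order $n^{2/3}$ columns and order $n^{2/3}$ steps of rowmotion, converge to the extended Airy sheet with explicit scaling constants. To our knowledge, no scaling limit of this action was previously known. Our second main theorem, Theorem \ref{thm:char}, identifies the limit. It says that there is only one random family of functions of two variables that solve the wave equation, collide by a specified reflection rule, and form an Airy line ensemble along the boundary of every quadrant. From Theorem \ref{thm:main} we recover homomesy in an asymptotic form, for boxes of all proportions. By Corollary \ref{cor:ergodic}, every bounded continuous statistic of the outer layers has nearly the same average on the orbits of almost all ideals. By Corollary \ref{cor:column}, the height of a single column fluctuates on the scale $n^{1/3}$, while its orbit average fluctuates by only $o(n^{1/3})$. No antipodal partner is needed, and the column need not lie in the frame. Finally, Proposition \ref{prop:sizes} shows that almost all ideals have orbit size divisible by $q$, whether or not $q$ is prime.

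Earlier proofs of convergence to the Airy sheet, such as \cite{DOV,DV,ACH,VW}, start from an exact or approximate last passage formula. The closest result to Theorem \ref{thm:char} is due to Dauvergne and F.~Syed \cite{DS}, who characterize the extended sheet by last passage across the two halves of one Airy line ensemble. For $K$-promotion, H.~Thomas and A.~Yong \cite{TY} give a last passage formula for the first row of the tableau. For the other rows Greene's theorem fails, because $K$-rectification is not unique. Our argument uses no last passage formula for rowmotion. We show instead that three layers never meet in the limit, we solve the collision of two layers exactly, and we prove that no information arrives from infinitely deep layers.

Section 2 collects definitions and the results that we quote. In Section 3, we use recombination to turn an orbit into a growth diagram and prove the deterministic lemmas. Section 4 contains the two main theorems. In Section 5, we deduce asymptotic homomesy, and in Section 6 we turn to orbit sizes.

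\section{Rowmotion and Airy sheet background}

We start with the combinatorial definitions. Write $J(P)$ for the set of order ideals of a finite poset $P$.

\begin{definition}
For $I\in J(P)$, let $\row(I)$ be the ideal generated by the minimal elements of $P\setminus I$. For $t\in\Z$, put $I_t=\row^t(I)$. The \emph{toggle} at $e\in P$ adds $e$ to an ideal or removes it if the result is an ideal, and otherwise does nothing.
\end{definition}

Rowmotion toggles every element once, from top to bottom \cite[Lemma 1]{CF}. We use this in the following form.

\begin{lemma}[\cite{CF}]\label{lem:CF}
An element $e$ lies in exactly one of $I_t$ and $I_{t+1}$ if and only if every element covered by $e$ is in $I_t$ and no element covering $e$ is in $I_{t+1}$.
\end{lemma}

\begin{definition}
Let $P=[A]\times[B]\times[C]$, $q=A+B+C-1$, and $I\in J(P)$. The \emph{height} of the column $(r,s)$ is $\pi_I(r,s)=\#\{h:(r,s,h)\in I\}$. The columns with first coordinate $r$ form the $r$th \emph{layer}. For $0\le \ell\le q$, put
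\[
\sh_\ell(I)=\{(r,s)\in[A]\times[B]:\ \pi_I(r,s)\ge C+r+s-1-\ell\}.
\]
\end{definition}

The sets $\sh_\ell(I)$ are Young diagrams that grow from the empty diagram to the $A\times B$ rectangle. Each step adds a \emph{rook strip}, meaning a set of boxes with no two in a row or column. Labelling each box by the step at which it appears gives the increasing tableau $T(r,s)=C+r+s-1-\pi_I(r,s)$, with entries in $[q]$. Up to conventions, this is the bijection of \cite{DPS}. We write $\lambda_r$ for the length of row $r$ of a diagram $\lambda$.

We now recall the limit objects. Convergence of random functions always means convergence in distribution, uniformly on compact sets and jointly in the index $r$.

The \emph{parabolic Airy line ensemble} \cite{PS,CH} is a random sequence of continuous functions $\cA_1>\cA_2>\cdots$ on $\R$ such that $(\cA_r(u)+u^2)_{r\ge1}$ is stationary in $u$. The law of $\cA_1(0)$ is the GUE Tracy--Widom law. We need two further facts. The first is part of the definition, and the second is due to X.~Wu.

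\begin{theorem}[\cite{PS}, {\cite[Section 2]{Wu}}]\label{thm:ALE}\
\begin{enumerate}
\item For each $u$, the points $\cA_r(u)+u^2$ form the determinantal process with kernel $\int_0^\infty\Ai(z+t)\Ai(z'+t)\,dt$.
\item For each $m\ge1$ and $u,u'$ in a compact interval, $\EE|\cA_r(u)-\cA_r(u')|^m=O(|u-u'|^{m/2})$, uniformly in $r$.
\end{enumerate}
\end{theorem}

Fix positive integers $a,b,c$ and let $P_n=[an]\times[bn]\times[cn]$. For a uniformly random $I\in J(P_n)$, the height $\pi_I(1,\xi n)$ is close to $n\psi(\xi)$, where $\psi$ is the following arc of the arctic ellipse \cite{CLP}:
\[
\psi(\xi)=\frac{c-a}{2}+\frac{(a^2+ab+ac-bc)\left(\xi-\frac{b-a}{2}\right)+2\sqrt{abc(a+b+c)(a+\xi)(b-\xi)}}{(a+b)^2},\qquad \frac{ab}{a+c}<\xi<b.
\]
This function is strictly concave and decreases from the value $c$. Fix $\xi$ in this range, and set
\[
p=\frac1{1-\psi'(\xi)},\qquad \kappa=-\frac{p^3\psi''(\xi)}2,\qquad \alpha=\left(\frac{p(1-p)}{2\kappa^2}\right)^{1/3},\qquad \sigma=\frac{\kappa\alpha^2}{p},
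\]
\[
N=\alpha n^{2/3},\qquad \ell_0=(c+\xi-\psi(\xi))n.
\]
Up to shifts by at most $r$, the function $\ell\mapsto\sh_\ell(I)_r$ is the $r$th of the nonintersecting walks that encode $I$ as a lozenge tiling of a hexagon. The limiting trajectory of the top walk has slope $p$ and second derivative $-2\kappa$ at $\ell_0/n$. The next statement is therefore the hexagon case of the main theorem of A.~Aggarwal and J.~Huang; see also \cite{Petrov}.

\begin{theorem}[\cite{AH}]\label{thm:edge}
If $I\in J(P_n)$ is uniformly random, then
\[
\frac{\sh_{\ell_0+Nu}(I)_r-\xi n-pNu}{p\sigma n^{1/3}}\longrightarrow\cA_r(u).
\]
\end{theorem}

Here and below, functions on $\Z$ or $\Z^2$ are interpolated linearly in each variable.

\begin{definition}
Let $f=(f_1,\dots,f_n)$ be continuous functions and let $x\le y$. A \emph{path} is a nonincreasing step function $[x,y]\to[n]$. It collects the increment of $f_m$ over the interval on which it equals $m$. Define $\Lambda^f_r(x,y)$ by requiring that $\Lambda^f_1+\dots+\Lambda^f_k$ be the largest total collected by $k$ paths that are disjoint on $(x,y)$.
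\end{definition}

\begin{theorem}\label{thm:sheet}
Let $f$ consist of $n$ independent two-sided standard Brownian motions.
\begin{enumerate}
\item \cite[Theorem 1.2]{DZ} The functions
\[
n^{1/6}\left(\Lambda^f_r(2n^{-1/3}x,\,1+2n^{-1/3}y)-2\sqrt n-2n^{1/6}(y-x)\right)
\]
converge to random continuous functions $\cS_r(x,y)$ on $\R^2$. The sequence $(\cS_r(0,\cdot))_{r\ge1}$ is a parabolic Airy line ensemble.
\item \cite{OY} For fixed $x_0$, the process $W(u)=\Lambda^f(x_0,x_0+u)$ is Dyson's Brownian motion started at the origin. In particular, it is a Markov process.
\item \cite[Proposition 4.1]{DOV} For $x_0\le x\le y$, we have $\Lambda^f(x,y)=\Lambda^W(x-x_0,y-x_0)$.
\item The field $\cS=(\cS_r)_{r\ge1}$ is stationary and mixing under the shifts $(x,y)\mapsto(x+\tau,y+\tau)$.
\end{enumerate}
\end{theorem}

Part (4) holds because $\cS$ is a function of the directed landscape that commutes with spatial shifts \cite[Definition 1.1 and Theorem 1.6]{DZ}, and the directed landscape is mixing under these shifts \cite[Appendix B]{BSS}.

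The function $\cS_1$ is the Airy sheet. The sum $\cS_1+\dots+\cS_k$ is the extended Airy sheet of \cite{DZ} evaluated at $k$ copies of $x$ and $k$ copies of $y$. We will call $\cS$ itself the \emph{extended Airy sheet}.

\section{Recombination and growth diagrams}

Everything in this section is deterministic. Recombination, introduced by D.~Einstein and Propp \cite{EP} and extended to higher dimensions by Vorland \cite{Vorland}, builds an ideal by reading different layers at different times. We need to let the time vary more freely.

\begin{definition}
A \emph{time function} on $P$ is a map $\theta:P\to\Z$ such that $\theta(e')-\theta(e)\in\{0,1\}$ whenever $e'$ covers $e$. The \emph{$\theta$-recombination} of $I$ is $\Delta_\theta I=\{e\in P:e\in I_{\theta(e)}\}$.
\end{definition}

\begin{lemma}\label{lem:recomb}
For every time function $\theta$, the map $\Delta_\theta$ is a bijection from $J(P)$ to itself.
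\end{lemma}

\begin{proof}
If $\theta$ is constant, then $\Delta_\theta$ is a power of $\row$. Otherwise, let $e$ be maximal among the elements where $\theta$ is smallest. Then $\theta$ equals $\theta(e)$ on the elements covered by $e$ and $\theta(e)+1$ on the elements covering $e$. Raising $\theta(e)$ by one gives a time function $\theta'$. By Lemma \ref{lem:CF}, $\Delta_\theta$ is $\Delta_{\theta'}$ followed by the toggle at $e$. The result follows by induction on $\sum_e(\max\theta-\theta(e))$.
\end{proof}

The next definition is the $K$-theoretic growth rule of Thomas and Yong \cite{TY}. When every step is a single box, it is S.~Fomin's rule for jeu de taquin \cite[Section A1.2]{EC2}.

\begin{definition}\label{def:growth}
A \emph{growth diagram} is an array of Young diagrams $\lambda(i,j)$ with two properties.
\begin{enumerate}
\item Increasing $j$ by one adds a rook strip, and increasing $i$ by one removes a rook strip.
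\item In a unit square, write
\[
\mu=\lambda(i,j),\qquad \nu=\lambda(i+1,j+1),\qquad \lambda^-=\lambda(i+1,j),\qquad \lambda^+=\lambda(i,j+1).
\]
Then a box lies in exactly one of $\mu$ and $\nu$ if and only if it is an \emph{isolated} box of $\lambda^+/\lambda^-$, that is, one that shares an edge with no other box of $\lambda^+/\lambda^-$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:diagram}
Let $I\in J([A]\times[B]\times[C])$. For $0\le j-i\le q$, put
\begin{equation}\label{eq:diagram}
\lambda(i,j)=\{(r,s)\in[A]\times[B]:\ \pi_{I_{i+r+s}}(r,s)\ge C+r+s-1-(j-i)\}.
\end{equation}
Then $\lambda$ is a growth diagram. Moreover, for each position $(i_0,j_0)$ there is a time function $\theta$, independent of $I$, such that the \emph{hook}
\[
\lambda(j_0,j_0),\ \lambda(j_0-1,j_0),\ \dots,\ \lambda(i_0,j_0),\ \lambda(i_0,j_0+1),\ \dots,\ \lambda(i_0,i_0+q)
\]
is the sequence $\sh_0(\Delta_\theta I),\dots,\sh_q(\Delta_\theta I)$.
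\end{proposition}

\begin{proof}
The $\ell$th term of the hook has first index $i(\ell)=\max(i_0,j_0-\ell)$. Put
\[
\theta(r,s,h)=i(C+r+s-1-h)+r+s.
\]
Since $i(\ell+1)-i(\ell)\in\{-1,0\}$, this is a time function, and the second claim follows from the definitions. Any two adjacent entries of $\lambda$ lie on a hook, so Lemma \ref{lem:recomb} gives property (1).

For property (2), fix a box $(r,s)$ and a position with $0<j-i<q$. Put $t=i+r+s$ and $h=C+r+s-1-(j-i)$. Regard a triple as lying in every ideal if its last coordinate is at most $0$, and in none if it exceeds $C$. Then
\begin{align*}
(r,s)\in\mu&\iff(r,s,h)\in I_t,&(r,s)\in\nu&\iff(r,s,h)\in I_{t+1},\\
(r,s)\in\lambda^+&\iff(r,s,h-1)\in I_t,&(r,s)\in\lambda^-&\iff(r,s,h+1)\in I_{t+1},\\
(r-1,s)\in\lambda^-&\iff(r-1,s,h)\in I_t,&(r+1,s)\in\lambda^+&\iff(r+1,s,h)\in I_{t+1},
\end{align*}
and similarly for $(r,s\pm1)$. For $h\in[C]$, property (2) is now Lemma \ref{lem:CF}. For $h\notin[C]$, the box lies in both or neither of $\mu$ and $\nu$, and we must check that it is not isolated. If $h\le0$, then $(r,s)\ne(A,B)$ because $j-i<q$, so $(r+1,s)$ or $(r,s+1)$ lies in $\lambda^+$. If $h>C$, then $(r,s)\ne(1,1)$ because $j-i>0$, so $(r-1,s)$ or $(r,s-1)$ is a box outside $\lambda^-$.
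\end{proof}

The sequences $\lambda(i,\cdot)$ encode the successive $K$-promotions of an increasing tableau \cite{Pe14}, so the first claim restates the equivalence of \cite{DPS}. The second claim shows that if $I$ is uniformly random, then Theorem \ref{thm:edge} applies along every hook.

We now study the rows of a growth diagram as functions of two variables.

\begin{definition}
Let $R=[x,x']\times[y,y']$ be a rectangle in $\Z^2$ or $\R^2$. Its \emph{initial corner} is $(x,y)$, and its \emph{initial sides} are the two sides that contain this corner. For a function $g$ on $R$, put
\begin{align*}
\partial_Rg&=g(x,y)+g(x',y')-g(x',y)-g(x,y'),\\
\Phi_R(g)&=\Big(g(x,y)-\min_{[x,x']}g(\cdot,y)-\min_{[y,y']}g(x,\cdot)\Big)_+,
\end{align*}
where $z_+=\max(z,0)$. The \emph{gaps} of a sequence of functions $\lambda_1\ge\lambda_2\ge\cdots$ are $g_r=\lambda_r-\lambda_{r+1}$, with $g_0=+\infty$.
\end{definition}

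\begin{lemma}\label{lem:rows}
On a unit square $R$ of a growth diagram,
\[
\partial_R\lambda_r=\begin{cases}1&\text{if }\lambda^+_r=\lambda^+_{r+1}=\lambda^-_r+1,\\-1&\text{if }r>1\text{ and }\lambda^-_{r-1}=\lambda^-_r=\lambda^+_r-1,\\0&\text{otherwise.}\end{cases}
\]
Hence on any rectangle $R$ where $g_{r-1}>0$ we have $\partial_R\lambda_r\ge0$, with equality if also $g_r>0$ on $R$.
\end{lemma}

\begin{proof}
If $\lambda^+_r-\lambda^-_r$ is $0$ or $2$, then $\mu_r=\nu_r=(\lambda^+_r+\lambda^-_r)/2$. Otherwise $\lambda^+/\lambda^-$ has one box in row $r$. If the box below it lies in $\lambda^+$, then it lies in both $\mu$ and $\nu$, by the rook strip condition. If there is a box above it outside $\lambda^-$, then it lies in neither. In the remaining case it is isolated and lies in exactly one. The last claim follows by summing over unit squares.
\end{proof}

Thus a row that touches neither neighbor is a function of $i$ plus a function of $j$. In other words, it solves the wave equation. Collisions are more delicate than for ordinary jeu de taquin, because they do not conserve boxes.

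\begin{example}
The diagrams $\lambda^-=\varnothing$, $\mu=\nu=(1)$, and $\lambda^+=(2,1)$ form a unit square with $\partial_R\lambda_1=0$ and $\partial_R\lambda_2=-1$. The second row loses a box that the first row does not gain.
\end{example}

The next lemma shows that these defects do not accumulate as long as only two rows interact.

\begin{lemma}\label{lem:two}
Let $R$ be a rectangle of a growth diagram on which $g_{r-1}>0$ and $g_{r+1}>0$. Then $\partial_R\lambda_r$ and $-\partial_R\lambda_{r+1}$ each differ from $\Phi_R(g_r)$ by at most $1$.
\end{lemma}

\begin{proof}
Take the initial corner to be $(0,0)$. Write $U=\lambda_r$, $V=\lambda_{r+1}$, $g=U-V$, and $G=g(0,0)$. Put $\gamma(i,0)=g(i,0)$ and $\gamma(i,j)=U(i,j-1)-V(i,j)$ for $j\ge1$. The rook strip condition gives
\[
(g(i,j-1)-1)_+\le\gamma(i,j)\le g(i,j).
\]
Let $\varepsilon_i=U(i,0)-U(i+1,0)$ and $\varepsilon'_i=V(i,0)-V(i+1,0)$. Both lie in $\{0,1\}$. Define
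\begin{align*}
m(j)&=\min_{k\le j}g(0,k),& d(i+1)&=\max\{d(i),\,G-g(i+1,0)\},\\
m'(j)&=\min_{k\le j}\gamma(0,k),& d'(i+1)&=\max\{d'(i),\,G-g(i,0)+\varepsilon_i\},
\end{align*}
with $d(0)=d'(0)=0$. Then $m-1\le m'\le m$ and $d\le d'\le d+1$. On the rectangle $[0,i]\times[0,j]$ we have $\Phi(g)=(d(i)-m(j))_+$. Let $E(i,j)$ and $E'(i,j)$ denote $\partial U$ and $-\partial V$ on this rectangle. It suffices to prove the exact formulas
\begin{equation}\label{eq:exact}
E(i,j)=(d'(i)-m(j))_+,\qquad E'(i,j)=(d(i)-m'(j))_+.
\end{equation}

\textbf{One step in $i$.} Let $H(j)=U(i,j)-U(i+1,j)$ and $H'(j)=V(i,j)-V(i+1,j)$. By Lemma \ref{lem:rows} and the hypothesis, $H$ can only change from $1$ to $0$. It does so at the first $j$ with $g(i,j)=0$. Similarly, $H'$ can only change from $0$ to $1$. It does so at the first $j$ with $\gamma(i,j)=0$ and $H(j-1)=1$. If $\varepsilon_i=1$, then $g(i,0)\ge1$, and $H$ is still $1$ just before the first zero of $\gamma(i,\cdot)$ because $\gamma\le g$. Therefore the following differences lie in $\{0,1\}$, and
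\begin{align}
E(i+1,j)-E(i,j)=1&\iff\varepsilon_i=1\text{ and }g(i,k)=0\text{ for some }k\le j,\label{eq:step1}\\
E'(i+1,j)-E'(i,j)=1&\iff\varepsilon_i=1,\ \varepsilon'_i=0,\text{ and }\gamma(i,k)=0\text{ for some }k\le j.\label{eq:step2}
\end{align}

\textbf{The induction.} Formula \eqref{eq:exact} is clear for $i=0$. Assume it for $i$, and abbreviate $d=d(i)$, $d'=d'(i)$, and $e=g(i,0)-G+d\ge0$. If $\varepsilon_i=0$, then none of $E,E',d,d'$ changes. So assume $\varepsilon_i=1$. Then $d'$ increases, by one, exactly when $e=0$ and $d'=d$. Likewise $d$ increases, by one, exactly when $e=0$ and $\varepsilon'_i=0$. Note that $e=0$ implies $d<G$. Substituting \eqref{eq:exact} gives, for $k\ge1$,
\begin{align}
g(i,k)&=e+[g(0,k)-m'(k)]+(m'(k)-d)_++(d'-m(k))_+,\label{eq:g}\\
\gamma(i,k)&=e+[\gamma(0,k)-m'(k)]+(m'(k)-d)_++(d'-m(k-1))_+.\label{eq:gamma}
\end{align}
All terms on the right are nonnegative.

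If \eqref{eq:g} vanishes at some $k\le j$, then $e=0$ and $d'\le m(k)=m'(k)\le d$. Hence $e=0$, $d'=d$, and $m(j)\le d$. Conversely, under these three conditions, the first $k$ with $g(0,k)\le d$ satisfies $g(0,k)=m(k)=m'(k)=d$, and \eqref{eq:g} vanishes there. These three conditions say exactly that $(d'-m(j))_+$ increases. By \eqref{eq:step1}, the first formula of \eqref{eq:exact} holds for $i+1$.

If \eqref{eq:gamma} vanishes at some $k\le j$, then $e=0$ and $m'(j)\le d$. Conversely, under these two conditions, the first $k$ with $\gamma(0,k)\le d$ satisfies $\gamma(0,k)=m'(k)$ and $m(k-1)\ge d+1\ge d'$, and \eqref{eq:gamma} vanishes there. By \eqref{eq:step2}, the second formula holds for $i+1$.
\end{proof}

We also need to control the rows inside a rectangle from their values on its boundary. The difficulty is that we will know nothing about the deeper rows, which push upward.

\begin{lemma}\label{lem:cell}
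Let $R$ be a rectangle of a growth diagram with initial corner $o$. Let $\eta\ge1$ and $K\ge1$, and put $\tilde\lambda_r(i,j)=\lambda_r(i,j)-p(j-i)$. Suppose that
\begin{enumerate}
\item each of $\tilde\lambda_1,\dots,\tilde\lambda_{K+2}$ varies by at most $\eta$ along each side of $R$, and
\item no two consecutive numbers among $g_1(o),\dots,g_{K+1}(o)$ are both at most $10\eta$.
\end{enumerate}
Then $|\tilde\lambda_r-\tilde\lambda_r(o)|\le5\eta$ on $R$ for all $r\le K$.
\end{lemma}

\begin{proof}
Call $k\in\{0,\dots,K+1\}$ \emph{wide} if $g_k(o)>10\eta$. Consecutive wide indices $k'<k$ differ by at most two. Suppose that $g_{k'}$ and $g_k$ are positive on a subrectangle $R'$ with initial corner $o$. If $k=k'+2$, then $\Phi(g_{k-1})\le2\eta$ on each subrectangle with this corner. So in either case Lemmas \ref{lem:rows} and \ref{lem:two} give
\begin{equation}\label{eq:five}
|\tilde\lambda_r-\tilde\lambda_r(o)|\le2\eta+2\eta+1\le5\eta\quad\text{on }R',\qquad k'<r\le k.
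\end{equation}
Every $r\le K$ satisfies $k'<r\le k$ for such a pair. It is thus enough to show that $g_k>0$ on $R$ for every wide $k$.

We use induction on $k$, the case $k=0$ being trivial. Write $R=[i_0,i_1]\times[j_0,j_1]$. Suppose $g_k$ has a zero, and let $i^*$ be the least first coordinate of a zero. By (1), $i^*>i_0$. Then \eqref{eq:five} holds on $R'=[i_0,i^*-1]\times[j_0,j_1]$. For $(i,j)\in R'$, apply Lemma \ref{lem:rows} to row $k+1$ on $[i_0,i]\times[j,j_1]$. This gives
\[
\tilde\lambda_{k+1}(i,j)\le\tilde\lambda_{k+1}(i_0,j)+\tilde\lambda_{k+1}(i,j_1)-\tilde\lambda_{k+1}(i_0,j_1)\le\tilde\lambda_{k+1}(o)+2\eta.
\]
Hence $g_k>3\eta$ on $R'$. A gap changes by at most one in each step, so $g_k$ has no zero with first coordinate $i^*$, a contradiction.
\end{proof}

\section{The scaling limit of rowmotion on $J([an]\times[bn]\times[cn])$}

We now state our first main result, using the constants of Section 2.

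\begin{theorem}\label{thm:main}
Fix positive integers $a,b,c$ and $\xi\in(\frac{ab}{a+c},b)$. Let $I\in J(P_n)$ be uniformly random, and put
\[
X^n_r(\tau,u)=\frac{\pi_{\row^{N\tau}(I)}(r,\ \xi n+pNu)-n\psi(\xi)+(1-p)Nu}{\sigma n^{1/3}}.
\]
Then, jointly in $r\ge1$ and uniformly for $(\tau,u)$ in compact subsets of $\R^2$,
\[
X^n_r(\tau,u)\longrightarrow\cS_r\big(\tau-pu,\ \tau+(1-p)u\big)
\]
in distribution, where $\cS$ is the extended Airy sheet.
\end{theorem}

Permuting the three chains preserves rowmotion, and complementing ideals inverts it. The theorem therefore describes rowmotion at every point of the arctic ellipse other than its six points of tangency.

\begin{example}
For the cube $a=b=c=1$, we have $\psi(\xi)=\frac12\big(\xi+\sqrt{3-3\xi^2}\big)$. At $\xi=\sqrt3/2$ we get $p=1/2$, $\alpha=(2/3)^{1/3}$, and $\sigma=\frac{\sqrt3}2(2/3)^{2/3}$. The limit is $\cS_r(\tau-u/2,\tau+u/2)$.
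\end{example}

To prove Theorem \ref{thm:main}, we characterize $\cS$ by the continuous versions of the properties found in Section 3.

\begin{definition}
A sequence of continuous functions $\Lambda_1\ge\Lambda_2\ge\cdots$ on $\R^2$, with gaps $g_r$, is \emph{reflected} if the following hold for every $r\ge1$ and every rectangle $R$.
\begin{enumerate}
\item[(R1)] If $g_{r-1}>0$ and $g_r>0$ on $R$, then $\partial_R\Lambda_r=0$.
\item[(R2)] If $g_{r-1}>0$ and $g_{r+1}>0$ on $R$, then $\partial_R\Lambda_r=-\partial_R\Lambda_{r+1}=\Phi_R(g_r)$.
\end{enumerate}
The \emph{hook} of $\Lambda$ at $(x_0,y_0)$ is the function of $u\in\R$ that equals $\Lambda(y_0-u,y_0)$ for $u\le y_0-x_0$ and $\Lambda(x_0,x_0+u)$ for $u\ge y_0-x_0$.
\end{definition}

The hook is the restriction of $\Lambda$ to the boundary of the quadrant $[x_0,\infty)\times[y_0,\infty)$, parametrized by $y-x$. The hypotheses of (R1) and (R2) are strict inequalities on compact sets, so both rules pass to locally uniform limits. Our second main result is the following.

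\begin{theorem}\label{thm:char}
A random sequence of continuous functions on $\R^2$ has the law of the extended Airy sheet if and only if it is almost surely reflected and each of its hooks is a parabolic Airy line ensemble.
\end{theorem}

The rules say nothing about three functions meeting, and they involve infinitely many functions. The following estimates deal with both points.

\begin{lemma}\label{lem:est}
Fix $u$, put $\zeta_k=\cA_k(u)+u^2$, and let $L\ge1$. There is a constant $c_0>0$ such that the following hold.
\begin{enumerate}
\item If $k\le c_0L^{3/2}$, then $\zeta_k<-L$ with probability at most $e^{-c_0L^{3/2}}$.
\item For fixed $m$, the probability that some $m+1$ of the points $\zeta_k$ lie in a subinterval of $[-L,\infty)$ of length $\epsilon$ is $O(L^{3/2}(L^{1/2}\epsilon)^m)$. For $m=2$ it is also $O(L^{11/2}\epsilon^8)$.
\item For fixed $k$, the probability that $\zeta_k-\zeta_{k+2}\le20\delta^{2/5}$ is $o(\delta^2)$ as $\delta\to0$.
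\item For fixed $k$, the probability that $\cA_k$ varies by at least $\delta^{2/5}$ on $[u,u+\delta]$ is $o(\delta^2)$, uniformly for bounded $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi_z=\Ai(z+\cdot)\in L^2(0,\infty)$. By Theorem \ref{thm:ALE}(1), the correlation function at $z_0<\dots<z_m$ is the Gram determinant of $\varphi_{z_0},\dots,\varphi_{z_m}$. The squared norm of the $l$th derivative of $\varphi_z$ in $z$ is $n_l(z)=\int_z^\infty(\Ai^{(l)})^2$, which decreases in $z$. The standard asymptotics of $\Ai$ give $n_l(-L)=O(L^{l+1/2})$, and show that $\int_{-L}^\infty n_0$ has order $L^{3/2}$.

The number of points in $[-L,\infty)$ is a sum of independent Bernoulli variables \cite{HKPV} with mean $\int_{-L}^\infty n_0$. Chernoff's bound gives (1).

By Hadamard's inequality, the Gram determinant is at most $n_0(z_0)^{m+1}$. For $m=2$, we may first replace the vectors by their successive divided differences. This bounds the determinant by
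\[
(z_1-z_0)^2(z_2-z_0)^2(z_2-z_1)^2\,n_0(z_0)n_1(z_0)n_2(z_0).
\]
Integrating these bounds over $-L\le z_0<\dots<z_m\le z_0+\epsilon$ gives (2).

Taking $L=\delta^{-1/10}$ in (1) and (2) bounds the probability in (3) by $O(\delta^{3.2-0.55})$. Finally, by Theorem \ref{thm:ALE}(2) and Kolmogorov's criterion, the H\"older seminorm of $\cA_k$ with exponent $0.49$ on a compact interval has all moments. Markov's inequality gives (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
We first check that $\cS$ has the two properties, and then prove uniqueness in three steps.

\textbf{The hooks of $\cS$.} Let $f$ and $W$ be as in Theorem \ref{thm:sheet}, let $y_0>x_0$, and put $u_0=y_0-x_0$. On $[0,u_0]$, the process $W'(u)=\Lambda^f(y_0-u,y_0)$ has the same law as $W$. Indeed, it arises in the same way from the Brownian motions $f_{n+1-m}(y_0)-f_{n+1-m}(y_0-u)$. By Theorem \ref{thm:sheet}(3), $W'$ is a function of $W|_{[0,u_0]}$, and $W'(u_0)=W(u_0)$. By the Markov property, $W'$ followed by $W|_{[u_0,\infty)}$ has the law of $W$. So all hooks of $\Lambda^f$ have the same law. The centering in Theorem \ref{thm:sheet}(1) depends only on $y-x$. Hence every hook of $\cS$ has the law of $\cS(0,\cdot)$, a parabolic Airy line ensemble.

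\textbf{$\cS$ is reflected.} By Theorem \ref{thm:sheet}(1), it suffices to prove (R1) and (R2) for $\Lambda^f$, for $r\le n-2$, on rectangles in $\{x<y\}$. We do this for every continuous $f$ on a compact interval. By uniform approximation, we may take $f$ piecewise linear. Adding the same linear function to each $f_m$ changes neither the gaps nor $\partial_R\Lambda^f_r$, so we may take each $f_m$ strictly increasing.

For small $\epsilon>0$, form a word $w$ by writing the letter $m$ each time $f_m$ crosses a level in $\epsilon\Z+\epsilon_m$. Choose the offsets $\epsilon_m$ so that no two crossings are simultaneous. Order the alphabet in reverse, and let $\lambda(i,j)$ be the RSK shape of $w_{i+1}\cdots w_j$. Deleting the first letter of a word acts on its recording tableau by a jeu de taquin slide, so $\lambda$ is a growth diagram \cite[Section A1.2]{EC2}. Let $i(x)$ count the crossings up to time $x$. By Greene's theorem \cite[Theorem A1.1.1]{EC2}, $\epsilon\lambda_r(i(x),i(y))\to\Lambda^f_r(x,y)$ uniformly as $\epsilon\to0$. The function $i(x)$ skips no integers, so Lemmas \ref{lem:rows} and \ref{lem:two} give (R1) and (R2) in the limit.

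\medskip
Now let $\Lambda$ and $\Lambda'$ both have the two properties, and fix a square $Q=[-M,M]^2$. Couple them so that their hooks at $(-M,-M)$ are equal. We will show that $\Lambda=\Lambda'$ on $Q$ almost surely. Since $M$ is arbitrary, this proves that they have the same law.

\textbf{Step 1: three functions never meet.} Every horizontal or vertical segment lies on a hook. Let $h_r$ be the H\"older seminorm of $\Lambda_r$ on $Q$ with exponent $0.49$. By Theorem \ref{thm:ALE}(2) and Kolmogorov's criterion in two variables, each moment of $h_r$ is bounded uniformly in $r$. Suppose $\Lambda_k=\Lambda_{k+2}$ somewhere in $Q$. Then for all small $\delta$, we have $\Lambda_k-\Lambda_{k+2}\le20\delta^{2/5}$ at some vertex of a grid of mesh $\delta$ in $Q$. There are $O(\delta^{-2})$ vertices, so Lemma \ref{lem:est}(3) shows that this has probability zero. The same holds for $\Lambda'$.

\textbf{Step 2: uniqueness above a positive gap.} Let $R\subseteq Q$ be a rectangle on which the $k$th gaps of both fields are positive. Suppose that their first $k$ functions agree on the initial sides of $R$. We claim that they agree on $R$.

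By Step 1, there is $\epsilon>0$ such that $\max(g_m,g_{m+1})>\epsilon$ on $R$ for all $m\le k$. Cut $R$ into a grid of cells so small that the first $k$ gaps of both fields vary by less than $\epsilon$ on each cell. Consider a cell on whose initial sides we already have agreement. Mark the indices $0$ and $k$, and mark each $m<k$ with $g_m>\epsilon$ at the initial corner. The marked gaps of both fields are positive on the cell, and consecutive marked indices differ by at most two. So (R1) and (R2) express the first $k$ functions of both fields on the cell by the same formulas in their values on the initial sides. The claim follows by induction over the cells.

\textbf{Step 3: no influence from infinite depth.} Let $K$ be large. Put $D=\lceil K^{0.8}\rceil$ and $\omega=K^{-0.35}$, and cut $Q$ into $D^2$ equal squares. With probability tending to one as $K\to\infty$, the following hold.
\begin{enumerate}
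\item[(i)] The first $K$ functions of both fields vary by less than $\omega/2$ on each square.
\item[(ii)] At each vertex of the grid, any $300$ consecutive gaps among $g_1,\dots,g_{K-1}$ include one that exceeds $\omega$.
\end{enumerate}
For (i), the uniform moment bounds give $\max_{r\le K}h_r\le K^{0.01}$ with probability tending to one, and then the variation is $O(K^{0.01-0.392})$. For (ii), apply Lemma \ref{lem:est}(1) and (2) with $L=K^{0.68}$, $m=300$, and $\epsilon=300\omega$. The probability of failure at one vertex is $O(K^{1.02-3})$, and there are $O(K^{1.6})$ vertices.

Assume (i) and (ii), and index the squares by $(e,e')$ with $0\le e,e'<D$. We show by induction on $e+e'$ that the first $K-300(e+e'+1)$ functions of the two fields agree on the square $(e,e')$. Put $K'=K-300(e+e')$. Each initial side of this square lies on the common hook or on an earlier square, so the first $K'$ functions agree there. By (ii), there is $k\in[K'-300,K'-1]$ with $g_k>\omega$ at the initial corner. This value is the same for both fields. By (i), both $k$th gaps are positive on the square, and Step 2 completes the induction.

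Thus, with probability tending to one, the first $K-600D$ functions agree on $Q$. Since $K-600D\to\infty$, the two fields agree on $Q$ almost surely.
\end{proof}

We can now find the limit of the growth diagram. This is the form of our first main theorem for $K$-promotion.

\begin{theorem}\label{thm:kpro}
Let $I\in J(P_n)$ be uniformly random, and let $\lambda$ be the growth diagram \eqref{eq:diagram}. Then
\[
\Lambda^n_r(x,y):=\frac{\lambda_r(Nx-\xi n,\ Ny-\xi n+\ell_0)-\xi n-pN(y-x)}{p\sigma n^{1/3}}\longrightarrow\cS_r(x,y).
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:recomb}, Proposition \ref{prop:diagram}, and Theorem \ref{thm:edge}, the restriction of $\Lambda^n$ to any sequence of lattice hooks converges to the parabolic Airy line ensemble.

We first prove tightness. Fix $K$ and $M$. Cut $[-M,M]^2$ into squares of side $\delta$, and move the cuts to the nearest lattice lines. Put $\eta=\delta^{2/5}p\sigma n^{1/3}$. Each of the $O(\delta^{-2})$ sides and corners of the cells lies on a hook. Let $n\to\infty$ and then $\delta\to0$. By Lemma \ref{lem:est}(3) and (4) and a union bound, the probability that the hypotheses of Lemma \ref{lem:cell} fail in some cell tends to zero. When they hold in every cell, each of $\Lambda^n_1,\dots,\Lambda^n_K$ varies by at most $10\delta^{2/5}$ on each cell. The values $\Lambda^n_r(0,0)$ are tight, so $\Lambda^n$ is tight by the Arzel\`a--Ascoli criterion.

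Let $\Lambda$ be a subsequential limit. Its hooks are parabolic Airy line ensembles. By Skorokhod's theorem, we may assume that the convergence is almost sure. If a gap of $\Lambda$ is positive on a rectangle, then for large $n$ the same gap of $\lambda$ is positive on the corresponding lattice rectangle. The linear centering affects neither the gaps nor $\partial_R$. The error $1$ in Lemma \ref{lem:two} vanishes after division by $p\sigma n^{1/3}$. So Lemmas \ref{lem:rows} and \ref{lem:two} show that $\Lambda$ is reflected. By Theorem \ref{thm:char}, it has the law of $\cS$.
\end{proof}

It remains to undo the recombination.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:diagram},
\[
\pi_{I_t}(r,s)\ge h\iff\lambda_r(i,j)\ge s,\qquad\text{where } i=t-r-s,\quad j=t+cn-1-h.
\]
Take integers of the form
\[
t=N\tau,\qquad s=\xi n+pNu,\qquad h=n\psi(\xi)-(1-p)Nu+z\sigma n^{1/3},
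\]
with $r,\tau,u,z$ bounded. In the coordinates of Theorem \ref{thm:kpro}, the position $(i,j)$ is
\[
x=\tau-pu+o(1),\qquad y=\tau+(1-p)u+o(1),
\]
and $N(y-x)=Nu-z\sigma n^{1/3}+r-1$. The equivalence therefore reads
\[
X^n_r(\tau,u)\ge z\iff\Lambda^n_r(x,y)\ge z-\frac{r-1}{\sigma n^{1/3}}.
\]
The admissible values of $z$ have spacing $o(1)$, and the functions $\Lambda^n_r$ are tight. Hence
\[
X^n_r(\tau,u)-\Lambda^n_r\big(\tau-pu,\ \tau+(1-p)u\big)\longrightarrow0
\]
in probability, uniformly on compact sets. Theorem \ref{thm:kpro} finishes the proof.
\end{proof}

\section{Asymptotic homomesy}

Theorem \ref{thm:main} concerns only about $n^{2/3}$ steps of rowmotion. Because its limit is mixing, it nevertheless controls averages over entire orbits, however long they are. For a statistic $f$ on $J(P_n)$, let $\bar f(I)$ be the average of $f$ over the orbit of $I$. Means and variances refer to a uniformly random $I$. Thus $f$ is homomesic exactly when $\Var\bar f=0$.

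\begin{definition}
A sequence of nonconstant statistics $f_n$ on $J(P_n)$ is \emph{asymptotically homomesic} if $\Var\bar f_n/\Var f_n\to0$.
\end{definition}

The \emph{profile} of $I$ is the sequence of functions $(X^n_r(0,\cdot))_{r\ge1}$, extended continuously in any fixed way beyond the box. We give such sequences the topology of locally uniform convergence of each term.

\begin{corollary}\label{cor:ergodic}
Let $F$ be a bounded continuous function of the profile, and let $f_n$ be the resulting statistic on $J(P_n)$. Then $\Var\bar f_n\to0$. In particular, the empirical distribution of
\[
\frac{\pi_{I'}(1,\lfloor\xi n\rfloor)-n\psi(\xi)}{\sigma n^{1/3}},
\]
as $I'$ runs over the orbit of $I$, converges in probability to the GUE Tracy--Widom law.
\end{corollary}

\begin{proof}
Fix $m$. The statistic $\frac1m\sum_{k=1}^mf_n\circ\row^{k\lfloor N\rfloor}$ has the same orbit averages as $f_n$. Averaging over orbits is a conditional expectation, so it does not increase variance. By Theorem \ref{thm:main},
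\begin{equation}\label{eq:var}
\limsup_{n\to\infty}\Var\bar f_n\le\Var\Big(\frac1m\sum_{k=1}^mF\big(u\mapsto\cS(k-pu,\ k+(1-p)u)\big)\Big).
\end{equation}
By Theorem \ref{thm:sheet}(4), the summands form a stationary mixing sequence. So the right side tends to zero as $m\to\infty$. For the last claim, take $F$ to be a bounded Lipschitz function of $X^n_1(0,0)$. The limit $\cS_1(0,0)$ has the Tracy--Widom law, and rounding $\xi n$ changes $X^n_1(0,0)$ by a quantity that tends to zero in probability.
\end{proof}

Column heights are the statistics in the refined homomesies of \cite{Vorland}. They are unbounded after scaling, so we need one more ingredient.

\begin{corollary}\label{cor:column}
Fix $r\ge1$, and let $f_n(I)=\pi_I(r,\lfloor\xi n\rfloor)$. Then
\[
\Var f_n\sim\sigma^2\Var(\cA_r(0))\,n^{2/3}\qquad\text{and}\qquad\Var\bar f_n=o(n^{2/3}).
\]
Thus the height of a single column is asymptotically homomesic.
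\end{corollary}

\begin{proof}
D.~Daykin, J.~Daykin, and M.~Paterson \cite{DDP} proved that the number of order-preserving maps from a finite poset to a chain that send a given element to $k$ is log-concave in $k$. So the law of $f_n$ is log-concave, and hence so are its upper and lower tail functions. The variables $Z_n=(f_n-n\psi(\xi))/(\sigma n^{1/3})$ converge to $\cA_r(0)$, so there is an $L$ such that $|Z_n|<L$ with probability at least $3/4$ for all $n$. Each tail function therefore drops by a factor of at least three across $[-L,L]$. By log-concavity, the $Z_n$ have uniformly exponential tails, and their moments converge. This gives the first claim. It also shows that \eqref{eq:var} remains valid for $Z_n$, which gives the second. The variance of $\cA_r(0)$ is positive because its law has no atoms.
\end{proof}

\begin{remark}
Recombination carries the orbits of rowmotion to those of each of the eight promotions $\mathrm{Pro}_v$ of \cite{DPS}, and it preserves the orbit average of every column height \cite{Vorland}. So Corollary \ref{cor:column} holds for all of these actions.
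\end{remark}

\section{Beyond the scaling window}

We end with a result on times of order $n$. Let $q=(a+b+c)n-1$. Cameron and Fon-der-Flaass conjectured, and Patrias and Pechenik \cite{PP} proved, that $q$ divides every orbit size when $q$ is prime. For almost all ideals, primality is not needed.

\begin{proposition}\label{prop:sizes}
The proportion of ideals in $J(P_n)$ whose orbit size is divisible by $q$ tends to one.
\end{proposition}

\begin{proof}
Let $T$ be the increasing tableau encoded by $\lambda(0,\cdot)$. It is uniformly random by Lemma \ref{lem:recomb} and Proposition \ref{prop:diagram}. We use two known facts. First, $\lambda_1(i+q,j+q)=\lambda_1(i,j)$, by Pechenik's theorem on frames \cite{Pe17}. Second, for $0\le m\le j\le q$, the diagram $\lambda(m,j)$ is the shape of a $K$-rectification of the part of $T$ with entries in $(m,j]$. By \cite[Theorem 6.1]{TY}, $\lambda_1(m,j)$ is the length of a longest strictly increasing subsequence of the reading word of that part. In particular, it depends only on the entries of $T$ that exceed $m$.

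Suppose $q$ does not divide the orbit size of $I$. Then $\lambda_1$ is invariant under the diagonal shift by a proper divisor $d$ of $q$. Put $m=d\lfloor q/(2d)\rfloor$, so that $q/3\le m\le q/2$. Then
\begin{equation}\label{eq:period}
\lambda_1(0,j)=\lambda_1(m,m+j)\qquad\text{for }0\le j\le m.
\end{equation}
Call two tableaux equivalent if they differ only in boxes of the first row where both have entries at most $m$. By the second fact, each class contains at most one tableau that satisfies \eqref{eq:period}.

Permute the chains so that $b\le a,c$. As $\xi$ decreases to $ab/(a+c)$, the number $c+\xi-\psi(\xi)$ tends to $ab/(a+c)$, which is less than $(a+b+c)/3$. By Theorem \ref{thm:edge}, we can therefore fix $\xi$ and $\epsilon>0$ such that $s=\lfloor\xi n\rfloor$ satisfies
\begin{equation}\label{eq:typical}
s+\epsilon n\le T(1,s)\le q/3
\end{equation}
with probability tending to one. If \eqref{eq:typical} holds, then the class of $T$ has at least $\epsilon n$ members. Indeed, for each $v\in[s,T(1,s)]$ we may replace $T(1,s')$ by $\min\{T(1,s'),\,v-s+s'\}$ for all $s'\le s$. So for each $d$, conditions \eqref{eq:period} and \eqref{eq:typical} hold together with probability at most $1/(\epsilon n)$. The number $q$ has at most $2\sqrt q$ divisors, and the result follows.
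\end{proof}

Our scaling limit concerns a fixed number of outer layers. In the middle of the box, many layers touch at once, and Lemma \ref{lem:two} no longer describes the motion. In particular, we have not shown that the cardinality of the whole ideal is asymptotically homomesic. We also do not know whether the second layer of a typical ideal returns to within $o(n^{1/3})$ of its position after $q$ steps. The first layer returns exactly.

\end{document}
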